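\documentclass[a4paper,10pt]{article}
\usepackage[margin=0.85in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{lem}{Lemma}[section]
\newtheorem{teo}[lem]{Theorem}
\newtheorem{prop}[lem]{Proposition}
\newcommand{\tth}{\mathtt{h}}
\newcommand{\hWB}{\mathtt{h}_{\mathrm{WB}}}
\newcommand{\e}{\epsilon}
\newcommand{\im}{\mathrm{i}}
\newcommand{\de}{\mathrm{d}}
\newcommand{\pa}{\partial}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\ks}{\mathfrak{s}}
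\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\tr}{tr}

\title{\bf The Benjamin-Feir threshold of Stokes waves\\ continues to zero depth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Berti, Maspero and Ventura proved that small Stokes waves become Benjamin-Feir unstable across an analytic curve of the depth-amplitude plane, which leaves the critical depth $\hWB=1.363\ldots$ towards shallower water. We prove that this curve continues globally and reaches zero depth. Each of its points is a limit of Benjamin-Feir unstable waves, and the whole curve stays uniformly away from the wave of greatest height. Hence the Benjamin-Feir cross occurs on an open set of Stokes waves at every depth outside a set which can accumulate only at zero. Up to this set, this proves a conjecture of Byrnes, Deconinck, Dyachenko and Semenova. At the remaining depths, if there are any, we obtain a degenerate form of modulational instability. The continuation combines Morse index bounds for Whitham's averaged Lagrangian with a parity argument, and uses no numerical computation.
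\end{abstract}

\tableofcontents

\section{Introduction and main result}

Stokes waves are the periodic traveling solutions of the gravity water waves equations. Their response to long wave perturbations depends on the depth. Benjamin-Feir \cite{BF}, Benjamin \cite{Be} and Whitham \cite{Wh} predicted that small waves of period $2\pi$ are unstable when the depth exceeds
$$\hWB=1.363\ldots$$
The signature of this instability is a cross of spectrum at the origin. It was established by Bridges-Mielke \cite{BrM}, see also Hur-Yang \cite{HY}, and in infinite depth by Nguyen-Strauss \cite{NS}. Berti, Maspero and Ventura then described all the eigenvalues near zero for waves of small amplitude $\e$.
\begin{itemize}
\item {\it Away from the critical depth} \cite{BMV1,BMV3}: these eigenvalues are purely imaginary if $\tth<\hWB$, and two of them trace a figure ``8'' if $\tth>\hWB$.
\item {\it Near the critical depth} \cite{BMV4}: the instability sets in across an analytic curve
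\begin{equation}\label{local}
\tth=\hWB+\underline{\tth}(\e),\qquad \underline{\tth}(\e)=-C\e^2+O(\e^3),\quad C>0 .
\end{equation}
\end{itemize}
The second result shows that $\hWB$ is not the true limit of the Benjamin-Feir instability, but it covers only an unspecified small interval of depths below $\hWB$. The instabilities proved for shallower water in \cite{BCMV}, and at arbitrary amplitude by Rodrigues-Sun-Yang \cite{RSY}, are of another kind: they are isolas away from the origin. For the passage from spectral to nonlinear instability see \cite{RS,BMV5}.

It is natural to ask how far the curve \eqref{local} goes. Byrnes, Deconinck, Dyachenko and Semenova \cite{BDDS} computed Benjamin-Feir unstable waves of finite amplitude at each depth that they examined, and conjectured that such waves exist in every finite depth. In informal terms our answer is the following.

\begin{teo}\label{informal}
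{\bf (Global Benjamin-Feir threshold)}
The curve \eqref{local} is the initial arc of a piecewise analytic curve of smooth Stokes waves along which the depth tends to zero. Every point of this curve is a limit of Benjamin-Feir unstable Stokes waves, and the curve stays uniformly away from stagnation. Benjamin-Feir unstable waves exist at all depths outside a set which can accumulate only at zero.
\end{teo}

\paragraph{Main result.} We now fix the setting and give the precise statements.
\\[1mm]
{\bf Stokes waves.} Gravity is $1$ and the bottom is $y=0$. We use the frame of the wave, oriented so that the fluid flows to the right. A {\it Stokes wave} consists of a smooth, even, $2\pi$-periodic function $\eta>0$, with $\eta_x<0$ on $(0,\pi)$, and of a stream function $\psi$, even and $2\pi$-periodic in $x$, such that
\begin{equation}\label{steady}
\Delta\psi=0\ \text{ in }0<y<\eta(x),\qquad \psi=0\ \text{ at }y=0,\qquad \psi=Q,\quad \tfrac12|\nabla\psi|^2+y=R\ \text{ at }y=\eta(x),
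\end{equation}
for constants $Q,R>0$. We write $u:=\psi_y$ and $w:=\psi_x$. Then $U:=u+\im w$ is the derivative of the complex potential $\phi+\im\psi$. The speed $c$ is the mean of $u$ along the bottom. The {\it depth} is
$$\tth:=R-c^2/2 ,$$
which is the parameter used in \cite{BMV3,BMV4}. We denote by $o(\tth)$ the {\it flat state} $\eta=\tth$, $u=\sqrt{\tanh\tth}$. The Stokes waves close to the flat states form the classical analytic family $\eta=\tth+\e\cos x+O(\e^2)$, $\e>0$.
\\[1mm]
{\bf Bloch-Floquet operator.} On the free surface set
$$\rho:=|U|^{-2},\qquad q:=\rho^2u-\pa_\phi\arg U .$$
These are $2\pi$-periodic functions of the conformal variable $\xi:=\phi/c$. Let $d:=Q/c$. The good unknown and the conformal change of variables of \cite{BMV3,BMV4} require no smallness. They reduce the linearized equations with Floquet exponent $\mu$ to the operator
$$
\cL_\mu=\begin{bmatrix}(\pa_\xi+\im\mu)\circ(c\rho)^{-1}&|D+\mu|\tanh(d|D+\mu|)\\ -q/(c\rho^2)&(c\rho)^{-1}(\pa_\xi+\im\mu)\end{bmatrix}
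$$
on $2\pi$-periodic functions. Its spectrum is invariant under $\lambda\mapsto-\bar\lambda$ and is conjugate to that of $\cL_{-\mu}$. We call a wave {\it Benjamin-Feir unstable} if, for some $\sigma\in\bC\setminus\bR$, the operator $\cL_\mu$ has eigenvalues
\begin{equation}\label{cross}
\im\sigma\mu+o(\mu),\qquad \im\bar\sigma\mu+o(\mu)\qquad\text{as }\mu\to0 .
\end{equation}
We use the following consequence of \cite{BMV3} and \cite[Theorems 1.1 and 1.3]{BMV4}. Let $\omega(k):=\sqrt{k\tanh k\tth}$ and $\sigma_0:=\omega(1)-\omega'(1)$.

\begin{teo}\label{BMV}
{\bf (Berti-Maspero-Ventura)}
For $\tth$ in a compact subset of $(0,\infty)$ and $\e>0$ small, the Stokes wave is Benjamin-Feir unstable if and only if $\tth>\hWB+\underline{\tth}(\e)$. In that case $\sigma=\sigma_0+O(\e)$ in \eqref{cross}.
\end{teo}

Our main result is the global counterpart of this theorem.

\begin{teo}\label{main}
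{\bf (Continuation to zero depth)}
There exist a connected real analytic surface $\cM$ of Stokes waves, with the flat states as boundary, an open set $\cU\subset\cM$ of Benjamin-Feir unstable waves, and an injective path $\gamma:[0,\infty)\to\cM$, locally a finite union of analytic arcs, with the following properties.
\begin{enumerate}
\item The path starts at $o(\hWB)$ along the curve \eqref{local} and meets no other flat state. The depth of $\gamma(t)$ tends to $0$ as $t\to\infty$.
\item Every $\gamma(t)$ lies in the closure of $\cU$.
\item On $\gamma$ and on $\cU$ one has $C_0c\le|\nabla\psi|\le\frac53c$ in the whole fluid, with an absolute constant $C_0>0$.
\item The set $\mathcal E$ of depths not attained on $\cU$ is contained in $(0,\hWB)$, and $\mathcal E\cap[\tth_1,\infty)$ is finite for every $\tth_1>0$.
\end{enumerate}
\end{teo}

We do not prove that $\mathcal E$ is empty: the unstable band along $\gamma$ could pinch at isolated points. Nor do we claim that $\gamma$ is a graph over the depth, or that the cross \eqref{cross} closes into a figure ``8''. A weaker kind of instability holds with no exceptional depth.

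\begin{teo}\label{every}
For every $\tth>0$ there is a Stokes wave of depth $\tth$, satisfying the bounds in item 3, such that $\cL_\mu$ has for all small $\mu\neq0$ an eigenvalue $\lambda(\mu)\to0$ with $\operatorname{Re}\lambda(\mu)\ge|\mu|$.
\end{teo}

\paragraph{Ideas and scheme of proof.}
In Section \ref{sec:var} we identify the numbers $\sigma$ in \eqref{cross} with the values at which a quadratic form $\cF_\sigma$ degenerates. They are the characteristic speeds of Whitham's modulation system \cite{Wh}. For general links of this kind see \cite{Se,BNR}.

In Section \ref{sec:morse} we show that the waves of Morse index at most two lie on a smooth surface and are uniformly far from stagnation. That the Morse index blows up near stagnation is an idea of Plotnikov \cite{Pl}, see also \cite{BDT}. For smoothness we play sign changes against orthogonality relations, as Frank and Lenzmann \cite{FL} do for ground states.

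In Section \ref{sec:index} we confine the two speeds which collide along \eqref{local}. They cannot leave the interval between $0$ and $3/2$ times the mean velocity, and the collision cannot escape to deep water.

One difficulty remains. Two speeds may cross without leaving the real axis, and we cannot exclude that this happens along whole curves. In Section \ref{sec:parity} we show that the relevant curves form a cycle modulo two. A parity count, in the spirit of global bifurcation theory \cite{Ra}, then shows that they cannot stop the threshold. Appendix \ref{app} contains the a priori bounds.

\section{Variational approach to the characteristic speeds}\label{sec:var}

{\bf Notation.} Let $\Omega:=\{0<x<\pi,\ 0<y<\eta(x)\}$. Its vertical sides are the {\it crest line} and the {\it trough line}. Subscripts $c,t$ denote values at the crest and at the trough. We set
$$\av{g}:=\frac1\pi\int_0^\pi g\,\de x,\qquad \av{g}_\phi:=\frac1\pi\int_0^{\pi c}g\,\de\phi,\qquad \iint g:=\frac1\pi\int_\Omega g\,\de x\,\de y ,$$
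the first two integrals being taken along the surface. Write $\log U=\tau+\im\theta$. For functions on the surface a prime is $\pa_\phi$. Bernoulli's law gives
\begin{equation}\label{surf}
x'=\rho u,\quad y'=-\rho w,\quad \tau'=e^{-3\tau}\sin\theta,\quad q=\tau'\cot\theta-\theta',\quad u'=qw,\quad w'+qu=\rho .
\end{equation}
The flow force $S:=R\eta-\frac12\eta^2+\frac12\int_0^\eta(u^2-w^2)\de y$ does not depend on $x$. We also put
$$h:=\av\eta,\quad u_m:=Q/h,\quad r:=u/u_m,\quad V:=\tfrac12\av{(\eta-h)^2},\quad T_u:=\tfrac12\iint(u-u_m)^2,\quad T_w:=\tfrac12\iint w^2$$
and $T:=T_u+T_w$. The corresponding measures on $\Omega$ are $\de T_u$, $\de T_w$, $\de T$. The next lemma is proved in Appendix \ref{app}.

\begin{lem}\label{bounds}
Every Stokes wave has the following properties.

(a) One has $u>0$, $q>0$, $u_c\le|U|\le u_t$, and $0<\theta\le\pi/4$ in $\Omega$. The function $u$ strictly increases down the crest line, along the bottom of $\Omega$ and up the trough line.

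(b) The integral quantities satisfy
\begin{gather}
2S=4Rh-3h^2-6V,\quad T_u-T_w=h(R-h-\tfrac12u_m^2)-2V,\quad 2T=Q(c-u_m),\quad 2(R-h)\ge c^2,\label{id1}\\
\int(1+r)\,\de T=2V,\qquad \int r\,\de T\ge2T_w .\label{id2}
\end{gather}

(c) One has $\eta_c<3h$, $\ 0<6V\le h^2-\frac13hu_m^2$ and $u_m<c<u_t<\frac53u_m$.
\end{lem}

In particular $u_m^2<3h$ and $\frac35h\le d\le h\le\tth\le R\le\frac92h$.

\subsection{The modulation form}

Let $y=Y(x,p)$, $0\le p\le1$, be the streamline $\psi=Qp$. We allow a period $2\pi L$ and rescale $x$ to $[0,\pi]$. For $Y(x,0)=0$, $Y_p>0$ and $\eta:=Y(\cdot,1)$ define
\begin{equation}\label{G}
\cG(Y,L,Q,R):=L\Big\langle\frac{Q^2}2\int_0^1\frac{1+L^{-2}Y_x^2}{Y_p}\,\de p+R\eta-\frac{\eta^2}2\Big\rangle
=L\Big(\frac{Q^2}{2h}+Rh-\frac{h^2}2+T-V\Big).
\end{equation}
Problem \eqref{steady} reads $\cG_Y=0$, with natural boundary conditions at $x=0,\pi$. At a solution
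$$\cG_L=S,\qquad \cG_Q=\Gamma:=Lc,\qquad \cG_R=A:=Lh .$$
We linearize at a Stokes wave, where $L=1$. Variations carry a dot, and $\zeta:=\dot Y$. The variation of $\psi-Q$ at a fixed point $(x,y)$ is
\begin{equation}\label{v}
v=\dot Q(\psi/Q-1)-u\zeta-\dot Lxw .
\end{equation}
We call $(\zeta,\dot L,\dot Q,\dot R)$ a {\it linearized solution} if it solves the linearization of $\cG_Y=0$. Equivalently, $\zeta$ is smooth, even and periodic, $v$ is harmonic, and
\begin{equation}\label{lin}
v_\psi-qv=\rho\dot R\qquad\text{on the surface.}
\end{equation}
In that case the variation of $\phi$ increases by $2\pi(\dot\Gamma-\dot Lu)$ over a period, and
\begin{equation}\label{dots}
\dot A=h\dot L+\av\zeta=\eta_t\dot L-\av{\rho v}_\phi,\qquad
\dot S=\dot R\eta-(uv)|_{y=\eta}+\int_0^\eta(uv_y-wv_x)\,\de y\quad\text{for all }x .
\end{equation}
We have $\cG(tY,tL,t^{3/2}Q,tR)=t^3\cG$. Linearizing Euler's identity gives
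\begin{equation}\label{euler}
\dot S+\tfrac32Q\dot\Gamma+R\dot A=2S\dot L+\tfrac32c\dot Q+2h\dot R .
\end{equation}

Let $\cG''[\zeta,\dot L,\dot Q]$ be the Hessian of $\cG$ at fixed $R$. If $\dot L=0$, expansion of \eqref{G} and an integration by parts, using $u_\psi=qu-\rho$ on the surface, give
\begin{equation}\label{A}
\cG''=\iint u^2|\nabla\zeta|^2-\av{\zeta^2}-2\frac{\dot Q}Q\av{|U|^2\zeta}+\frac{\dot Q^2}{Q^2}\iint|U|^2
=\iint|\nabla v|^2-\av{qv^2}_\phi=:\cA(v).
\end{equation}
The {\it Morse index} of the wave is the number of negative directions of $\cA$ among the $v\in H^1(\Omega)$ which vanish on the bottom. Since $w>0$ in $\Omega$ and $w_\psi=qw$ on the surface, $w$ is a first eigenfunction:
\begin{equation}\label{odd}
\cA(v)\ge0\ \text{ if $v$ vanishes on the sides and on the bottom, with equality only if }v\in\bR w .
\end{equation}

The {\it modulation form} is
\begin{equation}\label{F}
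\cF_\sigma(\zeta,\dot L):=\cG''[\zeta,\dot L,\sigma\dot A]-2\sigma^2\dot L\dot A+(h\sigma^2-2Q\sigma)\dot L^2,\qquad \dot A=h\dot L+\av\zeta .
\end{equation}
Here $\zeta\in H^1((0,\pi)\times(0,1))$ vanishes at $p=0$. This form is a compact perturbation of a positive definite one. It is polynomial in $\sigma$ and analytic with respect to the wave. For real $\sigma$ we denote by $\ind\cF_\sigma$ its number of negative directions. We call $\sigma\in\bC$ a {\it characteristic speed} if the complex bilinear extension of $\cF_\sigma$ has a kernel. Restriction to $\dot L=\av\zeta=0$ shows that
\begin{equation}\label{12}
\ind\cF_\sigma\le1\quad\Longrightarrow\quad\text{the Morse index is at most }2 .
\end{equation}
Differentiating \eqref{F}, we see that the kernel consists of the linearized solutions with
\begin{equation}\label{ker}
\dot Q=\sigma\dot A,\qquad \dot R=\sigma\dot\Gamma-\sigma^2\dot L,\qquad \dot S=\sigma\dot Q+(2Q\sigma-h\sigma^2)\dot L .
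\end{equation}
Indeed the second relation defines $\dot R$ as the coefficient of the variation of $\dot A$, and $\cG_R=A$. On the kernel
\begin{equation}\label{krein}
\tfrac12\pa_\sigma\cF_\sigma=(\dot\Gamma-2\sigma\dot L)\dot A+(h\sigma-Q)\dot L^2 .
\end{equation}

\begin{lem}\label{Wlem}
Fix $M:=\sigma h-Q$ at its value on the wave. Then $\cF_\sigma$ is the Hessian with respect to $(Y,k)$, $k:=1/L$, of
$$\cW:=\frac{M^2}{2h}-\frac{h^2}2+T-V,\qquad\text{where $T$ is computed with }\ u_m=\frac\sigma k-\frac Mh .$$
Moreover $\cW$ is stationary at the wave up to a linear function of $(h,k)$.
\end{lem}

\begin{proof}
Freeze $S$ and $c$. The function $\cG-SL-cQ$ is stationary at the wave. Subtracting its value and dividing by $L$ does not change its Hessian. After the substitution $Q=\sigma Lh-M$ it becomes, by \eqref{G}, the sum of $\cW+\frac12\sigma^2L^2h-\sigma ML$ and of an affine function of $(h,k)$. The Hessian of $\frac12\sigma^2L^2h-\sigma ML$ in $(h,k)$ is $2\sigma^2\dot L\dot A-(h\sigma^2-2Q\sigma)\dot L^2$.
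\end{proof}

\subsection{Characteristic speeds and Floquet eigenvalues}

\begin{prop}\label{floquet}
If $\lambda_n$ is an eigenvalue of $\cL_{\mu_n}$, $\mu_n\to0$ and $\lambda_n/(\im\mu_n)\to\sigma$, then $\sigma$ is a characteristic speed. If $\sigma$ is an isolated characteristic speed, then $\cL_\mu$ has an eigenvalue $\im\sigma\mu+o(\mu)$.
\end{prop}

\begin{proof}
We write $(\lambda,\mu)=(\im\sigma t,\nu t)$. Here $\nu=1$ would suffice, but the general case is used for Theorem \ref{every}.

Let $\varphi$ be a function on the surface which is multiplied by $e^{2\pi\im\mu}$ over a period. Extend it harmonically with Neumann condition on the bottom, and let $\Psi$ be its conjugate vanishing on the bottom. The pair $e^{-\im\mu\xi}(c\rho v,\varphi)$ is an eigenfunction of $\cL_\mu$ exactly when
$$v=q^{-1}(\varphi'-\lambda\rho\varphi),\qquad \cR\varphi:=\Psi'-v'+\lambda\rho v=0 .$$
We take the first equation as the definition of $v$. The operator $\cP:=e^{-\im\mu\xi}\cR e^{\im\mu\xi}:H^2\to L^2$ is Fredholm of index zero and holomorphic for small $t$. At $t=0$ it is self-adjoint and preserves parity, and its first derivative in $t$ reverses parity. By \eqref{odd} its even kernel at $t=0$ is spanned by $1$ and $u$. Let $\Pi$ be the orthogonal projector on this span. Then
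$$\cT(\sigma,\nu,t)(e,\chi):=\big(t^{-2}\Pi+t^{-1}(1-\Pi)\big)\cP(e+\im t\chi),\qquad e=b-au,\quad \Pi\chi=0,$$
is a Fredholm family of index zero, holomorphic also at $t=0$. We claim that its kernel at $t=0$ corresponds to the linearized solutions with
\begin{equation}\label{hom}
\dot L=\nu a,\quad \dot R=\sigma b,\quad \dot\Gamma=\nu b+\sigma a,\quad \nu\dot Q=\sigma\dot A,\quad \nu\dot S=\sigma\dot Q+(2Q\sigma\nu-h\sigma^2)a .
\end{equation}
For $\nu=1$ this is \eqref{ker}. The proposition then follows from the openness of invertibility, and from Hurwitz's theorem applied to a Lyapunov-Schmidt determinant of $\cT$.

In the kernel $\chi$ is odd. For $\varphi=e^{\im\mu\xi}(e+\im t\chi)$ we expand
$$(\varphi,\Psi,v)=(e,-aw,-aw)+\im t(\varphi_1,\Psi_1,v_1)+O(t^2),\qquad \varphi_1=\nu\xi e+\chi,\quad qv_1=\varphi_1'-\sigma\rho e .$$
By \eqref{surf}, $\cR\varphi=O(t^2)$ if and only if $v_1=\Psi_1+\sigma ay-\dot Q$ for a constant $\dot Q$. This formula extends $v_1$ harmonically, and \eqref{lin} holds with $\dot R=\sigma b$. Over a period $v_1$ increases by $-2\pi\nu aw$, and its potential $\varphi_1+\sigma ax$ increases by $2\pi(\nu e+\sigma a)$. So $v_1$ has the form \eqref{v} and the first three relations in \eqref{hom} hold. These steps can be reversed.

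It remains to impose that $\cR\varphi$ is orthogonal to $1$ and $u$ at order $t^2$. Let $P:=\int_0^\eta(u\Psi_y-w\Psi_x)\de y$, so that $P'=u\Psi'+w\varphi'$. By \eqref{surf},
$$\cR\varphi=(\Psi-v)'+\lambda\rho v,\qquad u\,\cR\varphi=(P-uv)'+\lambda(vx'+\varphi y').$$
We integrate over $-\pi<x<\pi$. The functions $\Psi-v$ and $P-uv$ are multiplied by $e^{2\pi\im\mu}$ over a period. By \eqref{dots}, their values at $x=\pi$ are $\im t(\dot Q-\sigma a\eta_t)$ and $\im t(\dot S-\dot R\eta_t-\sigma aQ)$, up to $O(t^2)$. The form $\Psi_1\de x+\varphi_1\de y$ is closed, so its integral along the surface equals $2\pi\nu\int_0^{\eta_t}e\,\de y=2\pi\nu(b\eta_t-aQ)$. Therefore, up to $O(t^3)$,
$$\int\cR\varphi\,\de\phi=-2\pi t^2(\nu\dot Q-\sigma\dot A),\qquad
\int u\,\cR\varphi\,\de\phi=-2\pi t^2\big(\nu\dot S-\sigma\dot Q-(2Q\sigma\nu-h\sigma^2)a\big).$$
This gives the last two relations in \eqref{hom}.
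\end{proof}

In particular a wave with an isolated non-real characteristic speed is Benjamin-Feir unstable. Having such a speed is an open condition.

\section{Stokes waves of low Morse index}\label{sec:morse}

This section constructs the surface $\cM$. The key point is the following nondegeneracy result.

\begin{prop}\label{nondeg}
If the Morse index is at most $2$, a linearized solution with $\dot L=\dot Q=\dot R=\dot A=\dot\Gamma=0$ vanishes.
\end{prop}

\begin{proof}
Suppose that $v\ne0$, with $v$ real. It is harmonic, even and periodic, vanishes on the bottom, and satisfies $v_\psi=qv$ on the surface. Since $\dot\Gamma=0$, there is a periodic holomorphic function $F=\varphi+\im v$ with $\varphi$ odd. The hypotheses give
\begin{equation}\label{orth}
\av{v}_\phi=Q\av{v_\psi}_\phi=0,\qquad \av{\rho v}_\phi=0 .
\end{equation}

{\it Step 1: $v$ changes sign at most twice between crest and trough.} The restrictions of $v$ to its nodal domains in $\overline\Omega$ span a space on which $\cA$ vanishes identically. If there were four domains, three of them would span such a space meeting the kernel of $\cA$ trivially, by unique continuation. This forces the index to be at least $3$. So there are at most three domains.

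Suppose that $v$ has alternating signs at four points of the surface. Two of them lie in the same domain, and a path joining them encloses another domain. The restriction of $v$ to the enclosed domain contradicts \eqref{odd}.

{\it Step 2: a third orthogonality relation.} By \eqref{euler}, $\dot S=0$. Let $P$ be the harmonic function with $\de P=\operatorname{Im}(U\de F)$ which vanishes on the bottom. On the surface $P=uv$ by \eqref{dots}, and $P_\psi=uqv-wv'=\rho v-(wv)'$ by \eqref{surf}. Hence $\av{uv}_\phi=Q\av{P_\psi}_\phi=0$. The functions $FU$ and $F\log U$ are periodic, holomorphic and real on the bottom. Cauchy's theorem gives
\begin{equation}\label{cauchy}
\av{\varphi w}_\phi=-\av{uv}_\phi=0,\qquad \av{v\tau}_\phi+\av{\varphi\theta}_\phi=0 .
\end{equation}

{\it Step 3: contradiction.} The function $\rho$ is strictly monotone. By \eqref{orth} and Step 1, $v$ changes sign exactly twice, say with signs $+,-,+$. The function $\tau=-\frac12\log\rho$ is strictly convex in $\rho$. Subtracting the affine function of $\rho$ which agrees with it at the two sign changes, we get $\av{v\tau}_\phi>0$.

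Next, $\varphi'=qv$ and $\varphi$ vanishes at the crest and at the trough. So $\varphi$ has signs $+,-$. The ratio $\theta/w=\theta e^{-\tau}/\sin\theta$ is decreasing, because $q>0$ implies
$$\Big(\log\frac\theta w\Big)'=\Big(\frac1\theta-\cot\theta\Big)\theta'-\tau'\le\tau'\Big(\frac{\cot\theta}\theta-\frac1{\sin^2\theta}\Big)<0 .$$
Since $\av{\varphi w}_\phi=0$, it follows that $\av{\varphi\theta}_\phi\ge0$. This contradicts \eqref{cauchy}.
\end{proof}

\begin{lem}\label{compact}
If the Morse index is at most $2$, then $u_c>C_0c$ with $C_0:=e^{-9\pi}/5$. A sequence of such waves, with depths in a compact subset of $(0,\infty)$, has a subsequence converging in $C^\infty$ to a wave of Morse index at most $2$ or to a flat state.
\end{lem}

\begin{proof}
Let $\chi(\tau):=\sin((\tau-\tau_0)/3)$ on an interval $(\tau_0,\tau_0+3\pi)\subset(\log u_c,\log u(0,0))$, and $\chi:=0$ elsewhere. By Lemma \ref{bounds}(a), $\chi(\tau)$ vanishes on the bottom. We use $|\nabla\tau|^2\de x\wedge\de y=\de\tau\wedge\de\theta$, Stokes' formula, \eqref{surf} and $\theta\le\pi/4$. With integrals along the surface,
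$$\pi\cA(\chi(\tau))=\int\big(\theta\chi_\tau^2-2\theta\chi\chi_\tau-\cot\theta\,\chi^2\big)\de\tau\le\Big(\frac19+\frac23-1\Big)\int\chi^2\de\tau<0 .$$
Three disjoint intervals of this kind therefore cannot exist. Thus $u_c\ge e^{-9\pi}u(0,0)$, and $u(0,0)\ge Q/\eta_c>u_m/3>c/5$.

It follows that $\hat\tau:=\tau-\log c$ is uniformly bounded. In the variable $\xi$,
\begin{equation}\label{nek}
\hat\tau_\xi=|D|\coth(d|D|)\,\theta=c^{-2}e^{-3\hat\tau}\sin\theta .
\end{equation}
Testing with $\sin\xi$ shows that $c^2\coth d$ is bounded above and below, and that it tends to $1$ if the waves become flat. For $d$ bounded below, iteration of \eqref{nek} bounds $\hat\tau$ and $\theta$ in every Sobolev space. A limit with $\theta\not\equiv0$ has $\theta>0$ on $(0,\pi)$ by Hopf's lemma. The index is lower semicontinuous.
\end{proof}

Consider the analytic equation $\cG_Y(Y,1,Q,R)=0$ for even periodic $Y\in C^{2,1/2}$. We call a Stokes wave {\it regular} if the derivative with respect to $(Y,Q,R)$ is onto. The derivative in $Y$ is a symmetric Fredholm operator. On an element $\zeta$ of its kernel, $\cG_{QY}[\zeta]=\dot\Gamma$ and $\cG_{RY}[\zeta]=\dot A$. By Proposition \ref{nondeg}, waves of Morse index at most $2$ are regular.

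Solutions close to a Stokes wave are Stokes waves, because $\eta_{xx}(0)<0<\eta_{xx}(\pi)$ by the corner version of Hopf's lemma, see \cite{CS}. Hence the regular waves and the flat states form a real analytic surface with boundary. Near the boundary $(\tth,\e)$ are coordinates. We define $\cM$ as the connected component which contains the flat states. By Lemma \ref{compact},
\begin{equation}\label{proper}
\tth\ \text{ is a proper map to $(0,\infty)$ on the set of points of $\cM$ of Morse index at most }2 .
\end{equation}

\section{Index of the modulation form}\label{sec:index}

\subsection{Two barriers}

\begin{prop}\label{barrier}
For every Stokes wave, $\ind\cF_\sigma\ge1$ if $0\le\sigma\le\frac32u_m$, and $\ind\cF_\sigma\ge2$ at both endpoints.
\end{prop}

\begin{proof}
Let $Y^t(x,p):=Y(ta+Lx,p)$ with $L=1+t\dot L$. Since $w=0$ on the sides,
$$\cG(Y^t,L,Q,R)=\frac1\pi\int_{ta}^{ta+\pi L}\Big(S+\int_0^\eta w^2\de y\Big)\de x=SL+2T_w+O(t^3).$$
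So $\cG''[\zeta,\dot L,0]=0$ on the plane $\zeta=(a+\dot Lx)Y_x$. This plane meets the kernel of $\cF_0$ trivially, since kernel elements have $\zeta_x=0$ at $x=0$ and $x=\pi$. Hence $\ind\cF_0\ge2$. If we take $\dot L=1$ and choose $a$ so that $\dot A=0$, we get $\cF_\sigma=h\sigma(\sigma-2u_m)$. This is negative for $0<\sigma\le\frac32u_m$.

Now let $\sigma=\frac32u_m$, so that $M=Q/2$. We evaluate $\cW$ at $B(hp+a(Y-hp))$ and at the wave number $k$, near $a=B=k=1$. With $h,u_m,V,r,\de T$ referring to the wave, formula \eqref{amp} gives
$$\cW=\frac{hu_m^2}{8B}-\frac{h^2B^2}2-a^2B^2V+\frac{(3B-k)^2}4\int\frac{a^2}{r+a(1-r)}\Big(\frac{\de T_u}{Bk^2}+B\,\de T_w\Big).$$
By Lemma \ref{Wlem} its Hessian in the direction $(\dot a,\dot B,\dot k)=(\alpha,\beta,\kappa)$ is a value of $\cF_\sigma$. The first two terms contribute $(\frac14hu_m^2-h^2)\beta^2\le-6V\beta^2$, by Lemma \ref{bounds}(c). Replacing $2V$ by $\int(1+r)\de T$, we find $\cF_\sigma\le\int f_u\,\de T_u+\int f_w\,\de T_w$, where
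\begin{align*}
f_u&=\tfrac{21}2\kappa^2-9\kappa\beta+\tfrac12\beta^2-(1+r)\big(6\alpha\kappa+\alpha^2+4\beta^2\big)+2r^2\alpha^2,\\
f_w&=\tfrac12\kappa^2-5\kappa\beta+\tfrac{21}2\beta^2-(1+r)\big(2\alpha\kappa-4\alpha\beta+\alpha^2+4\beta^2\big)+2r^2\alpha^2 .
\end{align*}
Take $\kappa=\frac23(\alpha+\beta)$ and add $(\alpha+2\beta)^2(\int r\,\de T-2T_w)$, which is nonnegative by \eqref{id2}. The two integrands become
$$\big(2r^2-4r-\tfrac13\big)\alpha^2-\tfrac23\alpha\beta-\tfrac{29}6\beta^2,\qquad
\big(2r^2-\tfrac43r-\tfrac{37}9\big)\alpha^2+\big(\tfrac{20}3r-\tfrac{74}9\big)\alpha\beta-\tfrac{83}{18}\beta^2 .$$
By Lemma \ref{bounds}, $0<r<\frac53$. The first form is negative definite in this range. The second is convex in $r$, and at $r=0$ and $r=\frac53$ it equals
$$-\tfrac{37}9(\alpha+\beta)^2-\tfrac12\beta^2\qquad\text{and}\qquad-\tfrac1{18}\big(14\alpha^2-52\alpha\beta+83\beta^2\big).$$
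Both are negative definite. So $\cF_\sigma$ is negative definite on a plane.
\end{proof}

\subsection{Two-dimensional kernels}

\begin{lem}\label{indef}
Let the Morse index be at most $2$ and let $\sigma\ge0$. Then $\dim\ker\cF_\sigma\le2$. In case of equality, $\pa_\sigma\cF_\sigma$ is nondegenerate and indefinite on the kernel.
\end{lem}

\begin{proof}
The relations below are homogeneous, so we use units in which $h=1$. Put
$$g:=\dot\Gamma-2\sigma\dot L,\quad s:=\sigma-Q,\quad J:=\sigma^2-\tfrac32c\sigma+R,\quad W:=2\sigma-\tfrac32Q,\quad X:=2S-2Q^2+Qs+3s^2 .$$
By Lemma \ref{bounds}, $J\ge1-c^2/16>0$. Inserting \eqref{ker} in \eqref{euler} gives $J\dot A=X\dot L+Wg$. By Proposition \ref{nondeg}, a kernel element is therefore determined by $(\dot L,g)$. By \eqref{krein},
$$\tfrac12J\,\pa_\sigma\cF_\sigma=Wg^2+Xg\dot L+Js\dot L^2 .$$
We must show that the discriminant
$$\Phi(\sigma):=X^2-4sWJ=(2S-2Q^2-s^2)^2+4sWN(\sigma)$$
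is positive. Here $N(\sigma):=N_0+\frac32(c-Q)\sigma$ is increasing, and by \eqref{id1}
$$N_0:=2S-R-\tfrac32Q^2=3(T_u-T_w),\qquad N(Q)=6T_u>0 .$$
If $\sigma>Q$, then $sWN>0$ and we are done. If $\frac34Q\le\sigma\le Q$, then $sWJ\le0$. Also $X>0$, because $2S-2Q^2\ge1-6V\ge Q^2/3$ and $Qs+3s^2\ge-Q^2/12$. So again $\Phi>0$.

Let $0\le\sigma<\frac34Q$. Then $0<sW\le\frac32Q^2$, and we may assume $N(\sigma)\le0$. Write $t:=\eta_t<1$. Since $u_t>Q/t$ and $\int u^2\de y\ge Q^2/t$ on the trough line, there is $\delta>0$ with
$$R=t+\frac{Q^2}{2t^2}+\delta,\qquad 2S\ge t^2+\frac{2Q^2}t+2t\delta .$$
If $2S<3Q^2$, then $Q^2(3t-2)>t^3$. In particular $t>2/3$, and
$$N_0\ge\frac{1-t}{2t^2}\big(Q^2(3t-1)-2t^3\big)>0,$$
against our assumption. So $2S\ge3Q^2$, and
$$\Phi(\sigma)\ge(2S-3Q^2)^2+6Q^2N_0=4S^2-6Q^2R\ge(t^2-Q^2/t)^2+2Q^2\delta>0 .\qedhere$$
\end{proof}

We record a consequence:
\begin{equation}\label{isol}
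\ind\cF_\sigma\le1\ \text{ for some }\sigma\ge0\quad\Longrightarrow\quad\text{the characteristic speeds are isolated.}
\end{equation}
Otherwise every $\sigma$ is characteristic, by analytic Fredholm theory. A two-dimensional kernel would give an isolated speed, by \eqref{12} and Lemma \ref{indef}. So the kernel is one-dimensional for all $\sigma\ge0$, and the index is constant. This contradicts $\ind\cF_0\ge2$.

\subsection{Small amplitude and large depth}

\begin{lem}\label{small}
Near a flat state put $\dot k=\kappa/\e$. In the variables $(\zeta,\kappa)$ the form $\cF_\sigma$ extends analytically to $\e=0$. For small $\e>0$ there are exactly two characteristic speeds near $[0,\frac32u_m]$, counted with multiplicity. They are close to $\sigma_0$ and have one-dimensional kernels. They are non-real if and only if $\tth>\hWB+\underline{\tth}(\e)$. When they are real, $\cF_\sigma$ has index $1$ at both.
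\end{lem}

\begin{proof}
Only $T$ depends on $k$, and it vanishes to second order at $Y=hp$. This gives the extension. We eliminate the interior values of $\zeta$, on which the form is positive definite. For $\eta=h+\sum a_n\cos nx$ this leaves
$$T-V=\tfrac14\sum_{n\ge1}\big(u_m^2nk\coth(nkh)-1\big)a_n^2+\text{cubic terms}.$$
Put $s:=\sigma-c$ and $\Lambda(k):=(\sigma-sk)^2/\omega(k)^2-1$. By Lemma \ref{Wlem}, the form at $\e=0$ is
\begin{equation}\label{flat}
\Big(\frac{s^2}\tth-1\Big)\dot h^2+\frac12\sum_{n\ge2}\big(c^2n\coth(n\tth)-1\big)\dot a_n^2+\Lambda'(1)\kappa\dot a_1+\frac14\Lambda''(1)\kappa^2 .
\end{equation}
The first term is negative, since $s^2\le c^2<\tth$, and the sum is positive. We have $\Lambda'(1)=-2(\sigma-\sigma_0)/c$, and $\Lambda''(1)=-2\omega''(1)/c>0$ at $\sigma=\sigma_0$. So \eqref{flat} degenerates only at $\sigma_0\in(0,c)$, with index $1$ and a one-dimensional kernel. Its Schur complement $-\Lambda'(1)^2/\Lambda''(1)$ has a double zero there. The claims follow by perturbation, Proposition \ref{floquet} and Theorem \ref{BMV}.
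\end{proof}

\begin{lem}\label{deep}
There is $\tth_*$ such that $\ind\cF_\sigma\ge2$ for every Stokes wave of depth $\tth\ge\tth_*$ and every $\sigma\in[0,\frac32u_m]$.
\end{lem}

\begin{proof}
Suppose that $\ind\cF_\sigma\le1$ along a sequence with $d\to\infty$. By \eqref{12} and the proof of Lemma \ref{compact}, we may assume that $(\hat\tau,\theta,c)$ converges smoothly to a solution of \eqref{nek} with $d=\infty$. In this proof we write $\tau,u,\rho,q$ for $\hat\tau,u/c,c^2\rho,cq$, we put $g:=c^{-2}$, and a bar is the mean in $\xi$.

We test $\cF_\sigma$ with $\dot L=0$ and with the harmonic $v$ which has given even surface values and the value $-\sigma\dot A$ on the bottom. Let $K$ equal $|D|\coth(d|D|)$ on nonzero modes and vanish on constants. By \eqref{dots} and \eqref{A},
\begin{equation}\label{test}
\cF_\sigma=\overline{vKv}-\overline{qv^2}+d^{-1}\big(\bar v-\sigma c^{-1}\overline{\rho v}\big)^2 .
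\end{equation}

{\it Case 1: the limit is not flat.} The form $\cA_\infty$ of the operator $|D|-q$ then has index at most $1$ on even functions. It is nonnegative on odd functions by \eqref{odd}, and $\cA_\infty(1)=-\bar q<0$. Following Weinstock and Hersch \cite{We,He}, choose a M\"obius map $m$ of the circle, with real coefficients, such that $\overline{q\operatorname{Re}m}=0$. Then $\operatorname{Re}m$ is $\cA_\infty$-orthogonal to $1$, so
$$0\le\cA_\infty(\operatorname{Re}m)+\cA_\infty(\operatorname{Im}m)=1-\bar q .$$
By \eqref{surf}, $(|D|-q)u=-g\rho$ and $\overline{\rho u}=1$. Since $\cA_\infty$ is not negative definite on the span of $1$ and $u$, we get $\bar q\le g\bar\rho^2$. Next, $\rho u=x_\xi=1+|D|y$, and $gy+1/(2\rho)$ is constant. Hence
$$\bar q=g\,\overline{\rho^2u}=g\bar\rho+E,\qquad E:=-\tfrac12\overline{\rho\,|D|\rho^{-1}}\ \ge\ 2\,\overline{\tau|D|\tau}\ \ge\ \log\bar\rho .$$
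The first inequality follows from the double integral formula for $|D|$ and $\sinh^2s\ge s^2$. The second is the Lebedev-Milin inequality $\log\overline{e^f}\le\bar f+\frac12\overline{f|D|f}$, see \cite{Du}, applied to $f=-2\tau$. Here $\bar\tau=0$, because $e^{-\bar\tau}=\overline{\rho u}=1$ by the mean value property. Thus $\bar q\le\bar\rho(\bar q-E)$, and
$$\log\bar\rho\le E\le\bar q\,(1-1/\bar\rho)\le1-1/\bar\rho .$$
This is impossible, since $\bar\rho>1$ by Jensen's inequality.

{\it Case 2: the limit is flat.} The Lyapunov-Schmidt reduction of \eqref{nek} at the simple eigenvalue $\coth d$ is uniform as $d\to\infty$. Let $\e$ be the first sine coefficient of $\theta$. For $d=\infty$ it gives $\theta=\e\sin\xi+\frac32\e^2\sin2\xi+O(\e^3)$ and $g=1-\e^2+O(\e^3)$. Hence
$$q=\coth d+\e q_1\cos\xi+\e^2(q_0+q_2\cos2\xi)+O(\e^3),\qquad (q_0,q_1,q_2)\to(1,2,4).$$
For $v=\alpha+\beta\big(\cos\xi+\e(\cos2\xi-1)\big)$, formula \eqref{test} gives $\cF_\sigma=-(1+o(1))(\alpha^2+\e^2\beta^2)$. This is again a contradiction.
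\end{proof}

\section{Parity argument and proof of Theorems \ref{main} and \ref{every}}\label{sec:parity}

Let $\Sigma$ be the set of pairs $(\ks,\sigma)$ such that $\ks\in\cM$ is not flat, $0\le\sigma\le\frac32u_m$, and $\cF_\sigma$ has index $1$ and a nontrivial kernel. By Proposition \ref{barrier}, $\Sigma$ is closed away from the flat states and avoids the endpoints $\sigma=0$ and $\sigma=\frac32u_m$. Its waves have Morse index at most $2$ and depth less than $\tth_*$.

Near a point of $\Sigma$, let $m(\ks,\sigma)$ be the Schur complement of $\cF_\sigma$ on the kernel at that point. It is an analytic symmetric matrix of size $1$ or $2$, real for real $\sigma$, and $\ind\cF_\sigma=1+\ind m$. The nearby characteristic speeds are the zeros of $\det m$. They have finite multiplicity by \eqref{isol}.

\paragraph{The set of double kernels.} Let $Z\subset\Sigma$ be the closed set where the kernel is two-dimensional. By Lemma \ref{small} it does not accumulate at flat states. At a point of $Z$, Lemma \ref{indef} provides a basis in which $\pa_\sigma m$ is off-diagonal and nonzero. Solve $m_{12}=0$ for $\sigma=\sigma(\ks)$, and let $a(\ks),b(\ks)$ be the diagonal entries of $m(\ks,\sigma(\ks))$. Locally
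$$Z=\{\sigma=\sigma(\ks),\ a=b=0\}.$$
The points near which $a\equiv b\equiv0$ form an open and closed subset of $Z$. Its projection is open and closed in $\cM$ and contains no flat state, so it is empty. Thus $Z$ is locally a finite union of analytic arcs and points.

Across a generic point of an arc, $|a|+|b|$ vanishes to a finite order $j$. This order does not depend on the choices made. Indeed $|a|+|b|$ is comparable to $\min_\sigma|m(\ks,\sigma)|$, and $|m|$ is comparable to the largest modulus of the two small eigenvalues of $\cF_\sigma$. We call the arc {\it odd} if $j$ is odd.

\begin{lem}\label{cycle}
An even number of odd half-arcs issue from each point of $Z$.
\end{lem}

\begin{proof}
Let $f$ be a greatest common divisor of the real analytic germs $a$ and $b$. The germs $a/f$ and $b/f$ have at most an isolated common zero. So the odd half-arcs are those across which $f$ changes sign. On a small circle $f$ changes sign an even number of times.
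\end{proof}

\paragraph{The threshold set.} Let $\cC\subset\cM$ consist of $o(\hWB)$ and of the waves $\ks$ for which some $(\ks,\sigma)\in\Sigma$ is a limit of pairs $(\ks_n,\sigma_n)$, with $\sigma_n$ a non-real characteristic speed of $\ks_n$. By Lemma \ref{small}, $\cC$ accumulates at no flat state other than $o(\hWB)$, and near that point it is the curve \eqref{local}. In particular $\cC$ is closed.

We use basic facts on semianalytic sets, for which see \cite{BM}. Locally $\{\det m=0,\ \operatorname{Im}\sigma\ne0\}$ is semianalytic, with finite fibers over $\cM$. So its frontier has dimension at most $1$. Hence $\cC$ is a locally finite graph with analytic edges.

\begin{prop}\label{noncompact}
The connected component $\cC_*$ of $o(\hWB)$ in $\cC$ is not compact.
\end{prop}

\begin{proof}
Suppose that it is compact. By Sard's theorem it has a compact neighborhood $\mathcal D$ whose frontier $\pa\mathcal D$ is a finite union of smooth curves disjoint from $\cC$. We can take these curves transversal to the line of flat states, and meeting the projection of $Z$ only transversally, at generic points of its arcs. The flat states in $\mathcal D$ form finitely many compact intervals, one of which has $\hWB$ in its interior. So an odd number of endpoints of $\pa\mathcal D$ have depth less than $\hWB$.

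For a non-flat $\ks\in\pa\mathcal D$ outside the projection of $Z$, let $n(\ks)$ be the number of $\sigma$ with $(\ks,\sigma)\in\Sigma$, counted with multiplicity. Since $\ks\notin\cC$, these zeros of $\det m$ stay real under perturbation. So $n$ is locally constant. By Lemma \ref{small}, $n=2$ near an endpoint of depth less than $\hWB$, and $n=0$ near the other endpoints.

Consider a point of $Z$ above $\pa\mathcal D$. The two zeros of $\det m$ near it are real for all nearby waves. At such a zero $m$ has rank at most one, so each of its entries is bounded by $|\tr m|$. Moreover
$$|\sigma-\sigma(\ks)|\le C|m_{12}|,\qquad m_{11}=a+o(1)(\sigma-\sigma(\ks)),\qquad m_{22}=b+o(1)(\sigma-\sigma(\ks)).$$
It follows that $\tr m=(1+o(1))(a+b)$ and $|a|+|b|\le C|a+b|$. Hence both zeros belong to $\Sigma$ if $a+b>0$, and neither does if $a+b<0$. Also $a+b$ vanishes exactly to order $j$. So an odd arc changes $n$ by $\pm2$, and any other arc leaves it unchanged.

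Summing along $\pa\mathcal D$, we find that an odd number of points of odd arcs lie above $\pa\mathcal D$. But the odd arcs above $\mathcal D$ form a finite graph, and by Lemma \ref{cycle} these points are exactly its vertices of odd degree. Their number must be even.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The graph $\cC_*$ is connected, locally finite and not compact. So it contains an injective path $\gamma$ which starts at $o(\hWB)$ and eventually leaves every compact set. The waves on $\gamma$ have Morse index at most $2$ and depth at most $\tth_*$. By \eqref{proper} the depth tends to $0$. This proves item 1.

Let $\cU$ be the set of waves in $\cM$ which have an isolated non-real characteristic speed and satisfy $u_c>C_0c$. It is open, and its waves are Benjamin-Feir unstable by Proposition \ref{floquet}. Items 2 and 3 follow from the definition of $\cC$ and Lemmata \ref{bounds} and \ref{compact}.

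Small waves in $\cU$ attain all depths $\tth\ge\hWB$, by Lemma \ref{small} and \eqref{local}. Given $\tth_1<\hWB$, take a compact part of $\gamma$ whose depths cover $[\tth_1,\hWB]$, and the compact set of limit pairs $(\ks,\sigma)$ above it. Cover this set by finitely many small neighborhoods, in each of which $\det m$ is a unit times a Weierstrass polynomial in $\sigma$. The waves for which such a polynomial has a non-real root form a semianalytic set, relatively compact in $\cM$ and contained in $\cU$. It has finitely many components. The depths of all these waves therefore form a finite union of intervals, whose closure contains $[\tth_1,\hWB]$. This proves item 4.
\end{proof}

Theorem \ref{every} is obtained from an infinite characteristic speed. This is the degeneracy associated with extrema of the energy in \cite{ZS,DMP,BDDS}.

\begin{proof}[Proof of Theorem \ref{every}]
Put $\sigma=1/\nu$ and $\dot L=\nu a$. Then
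$$\cF_\sigma=\cG''[\zeta,\nu a,\dot Q]-2a\dot Q+(h-2Q\nu)a^2\qquad\text{on the hyperplane }\dot A=\nu\dot Q .$$
This family is analytic at $\nu=0$, where we call it $\cF_\infty$, and \eqref{12} still holds. With $\dot R$ as Lagrange multiplier, its kernel is described by \eqref{hom} with $\sigma=1$. At $\nu=0$ this gives $\dot L=\dot A=0$, $\dot\Gamma=a$, $\dot Q=ha$, and \eqref{euler} gives $\dot S=2h\dot R+\frac32(ch-Q)a$. On the kernel
$$\tfrac12\pa_\nu\cF=a\dot S-\dot R\dot Q-Qa^2=ha\dot R+\tfrac12(3ch-5Q)a^2 ,$$
which is nondegenerate in $(a,\dot R)$. So Lemma \ref{indef} and \eqref{isol} extend to $\sigma=\infty$.

We claim that some wave of the prescribed depth $\tth_0$ has $\cF_\infty$ degenerate, with index at most $1$. In \eqref{flat}, replace $(\dot h,\kappa)$ by $\nu(\dot h,\kappa)$ and let $\nu\to0$. The first term becomes $\dot h^2/\tth$ and the last two become $-2\kappa\dot a_1/c+\kappa^2/(2c^2)$. So at the flat state the rescaled form is nondegenerate of index $1$. If the claim were false, the set where $\ind\cF_\infty\le1$ would be open and closed in the level set $\{\tth=\tth_0\}\subset\cM$. It would be compact by \eqref{proper}. Its arcs across which $\tth-\tth_0$ changes sign would form a finite graph whose only vertex of odd degree is $o(\tth_0)$. This is impossible.

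The wave just found satisfies the bounds in item 3, by \eqref{12} and Lemmata \ref{bounds} and \ref{compact}. A Lyapunov-Schmidt determinant of $\cT(1,\nu,t)$ vanishes at $\nu=t=0$, but not identically on $t=0$. By Puiseux's theorem it vanishes on a curve through the origin on which $t\not\equiv0$. On this curve $\nu\not\equiv0$ as well. Indeed the eigenvalues of $\cL_0$ are isolated, because $\cR$ is invertible for large real $\lambda$. We may thus parametrize the curve so that
$$\mu=\nu t=s^{l},\qquad \lambda=\im t=\alpha s^j(1+O(s)),\qquad \alpha\ne0,\quad 0<j<l .$$
The exponent $\mu$ is real on the rays $\arg s=0$ and $\arg s=\pi/l$. The limiting arguments of $\lambda$ on them differ by $\pi j/l\in(0,\pi)$. So on one of them $|\operatorname{Re}\lambda|\ge C|\mu|^{j/l}$. The symmetries of the spectrum conclude the proof.
\end{proof}

\appendix
\section{A priori bounds for Stokes waves}\label{app}

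We prove Lemma \ref{bounds}. Part (a) is classical. A sharper slope bound on the global branch is due to Amick \cite{Am}.

\paragraph{Proof of (a).} The maximum principle gives $u>0$, and $w>0$ in $\Omega$. Hopf's lemma for $w$ on the sides and on the bottom gives the monotonicity of $u$. The maximum principle for $\tau$ then gives $u_c\le|U|\le u_t$. The pressure $\wp:=R-y-\frac12|U|^2$ is superharmonic, vanishes on the surface, and has $\wp_y=-1$ on the bottom. So $\wp\ge0$, and $q=-\rho\,\wp_\psi>0$ by Hopf's lemma.

The harmonic function $\tau_\phi$ is positive in $\Omega$. Hence $\beta:=\arctan(\theta_\phi/\tau_\phi)+2\theta$ is harmonic, with upper limits at most $\pi/2$ on the sides and on the bottom. If $\sup\beta>\pi/2$, it is attained on the open surface. Put $s:=\theta'/\tau'$ at that point. From $\beta'=0$, the Cauchy-Riemann equations and \eqref{surf},
$$0\le\beta_\psi=\tau'(s\cot\theta-1-2s^2).$$
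So $s>0$ and $\tan\theta\le s/(1+2s^2)$. This implies $2s\tan\theta+\tan^2\theta<1$, that is $\beta<\pi/2$, a contradiction. Thus $\beta\le\pi/2$. At the maximum of $\theta$ we have $\theta'=0$, and therefore $\theta\le\pi/4$.

\paragraph{Proof of (b).} Stationarity of $\cG$ under $Y\mapsto BY$ gives $\iint(u^2-w^2)=2h(R-h)-4V$. This yields the first two identities in \eqref{id1}. The third follows from $\iint|U|^2=Qc$. By Cauchy's theorem for $U^2\de z$, the mean of $u^2$ along the bottom is $2(R-h)$, whence the last inequality.

In the variables $(x,p)$ the densities of $\de T_u$ and $\de T_w$ are proportional to $u_m^2(Y_p-h)^2/Y_p$ and $u_m^2h^2k^2Y_x^2/Y_p$, and $r=h/Y_p$. So the deformation $Y\mapsto hp+a(Y-hp)$ keeps $h$ fixed and acts by
\begin{equation}\label{amp}
V\mapsto a^2V,\qquad (\de T_u,\de T_w)\mapsto\frac{a^2}{r+a(1-r)}\,(\de T_u,\de T_w).
\end{equation}
Stationarity at $a=1$ is the identity in \eqref{id2}. With \eqref{id1} it gives
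$$\int r\,\de T-2T_w=2V-T_u-3T_w=\tfrac12h\big(2(R-h)-c^2+(c-u_m)^2\big)\ge0 .$$

\paragraph{Proof of (c).} First use units with $h=1$, and write $\eta_c=1+E$. On the crest line $\int u^2\de y\ge Q^2/\eta_c$ and $u_c\le Q/\eta_c$. From \eqref{id1} and $2R=2\eta_c+u_c^2$ we obtain
$$0<6V\le E(2-E)+u_c^2(1-E)-\frac{Q^2}{1+E}.$$
Hence $E<2$. The sum of the last two terms is at most $-2EQ^2/(1+E)^2$ if $E\le1$, and at most $-Q^2/3$ if $E\ge1$. In both cases it is at most $-E(2-E)Q^2/3$. So $6V\le E(2-E)(1-Q^2/3)\le1-Q^2/3$.

The inequalities $u_m<c<u_t$ follow from (a) and \eqref{id1}. Now use units with $u_m=1$. Evaluating $S$ on the two sides gives
$$\tfrac14(u_t^2-1)^2-\int_0^{\eta_t}(u(\pi,y)-1)^2\de y=\tfrac14(1-u_c^2)^2-\int_0^{\eta_c}(u(0,y)-1)^2\de y .$$
On the trough line $1<u\le u_t$, and $\int(u-1)\de y=h-\eta_t\le\frac12(u_t^2-1)$ by \eqref{id1}. So the left side is at least $\frac14(u_t^2-1)(u_t-1)^2$. On the crest line $\wp\ge0$ means $u\le s:=\sqrt{2(R-y)}$, and $s$ covers $[u_c,1]$. So the right side is at most
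$$\int_{u_c}^1\big(s(1-s^2)-s(1-s)^2\big)\de s\le\int_0^12s^2(1-s)\,\de s=\frac16 .$$
Thus $(u_t^2-1)(u_t-1)^2\le\frac23$. The left side is increasing for $u_t>1$ and equals $\frac{64}{81}$ at $u_t=\frac53$. Therefore $u_t<\frac53$. \qed

\end{document}
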